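\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathbb A}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\inte}{int}

\newtheorem*{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{question}{Question}

\begin{document}

\title{On the geometry of bounded Siegel discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a transcendental entire function with a bounded Siegel disc whose boundary is a pseudo-circle of positive area. Hence a bounded invariant Fatou component of an entire function need not be a Jordan domain, which answers a question of Mart\'i-Pete, Rempe and Waterman. The Siegel disc can be chosen to approximate any given simply connected domain. Moreover, such examples are dense among the entire functions that have an indifferent fixed point and no critical points. The proof is an inductive approximation in which every intermediate function has an unbounded Siegel disc.
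\end{abstract}

\maketitle

\section{Introduction}

Consider an entire function $f$ that is not affine. Its \emph{Fatou set} is the largest open set on which the iterates $f^n$ form a normal family, and the components of this set are the \emph{Fatou components}. Such a component $\Omega$ is \emph{invariant} if $f(\Omega)\subseteq\Omega$, and \emph{wandering} if its forward images lie in pairwise distinct components. A fixed point is \emph{indifferent} if its multiplier has the form $e^{2\pi i\theta}$ with $\theta\in\R$. When an indifferent fixed point lies in the Fatou set, the \emph{rotation number} $\theta$ is irrational, and on the component containing the point $f$ is conformally conjugate to the rotation $R_\theta(z)=e^{2\pi i\theta}z$ of a round disc. This component is called a \emph{Siegel disc}. We refer to~\cite{Bergweiler} for background.

This paper is about the boundaries of Siegel discs. For rational maps, a conjecture of Douady and Sullivan predicts that they are always Jordan curves. This is known for rotation numbers of bounded type~\cite{Zhang}, and for quadratic polynomials with almost every rotation number~\cite{PZ} or with one of high type~\cite{Cheraghi,SY}. Zakeri~\cite{Zakeri} obtained Jordan boundaries for a class of transcendental entire functions. Entire functions can also have unbounded Siegel discs~\cite{Herman85}, and these always have complicated boundaries~\cite{BW}. In the transcendental setting the problem therefore concerns bounded discs.

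Wandering domains are far more flexible. Using approximation theory, Boc Thaler~\cite{BocThaler} and Mart\'i-Pete, Rempe and Waterman~\cite{MRW} realized very general bounded domains as wandering domains, and U\v{c}akar~\cite{Ucakar} recently treated unbounded ones. These constructions do not produce invariant components. Motivated by the results for polynomials, the authors of~\cite{MRW} asked whether a bounded invariant Fatou component of an entire function must be bounded by a simple closed curve, see~\cite[Question 1.18]{MRW}.

The closest earlier work deals with maps that are not entire. Handel~\cite{Handel} and Herman~\cite{Herman86} built smooth diffeomorphisms with an invariant pseudo-circle. Ch\'eritat~\cite{Cheritat} then used Runge's theorem to construct a univalent map with a Siegel disc that is bounded by a pseudo-circle and is compactly contained in the domain of the map. Related methods give, again for locally defined maps, invariant continua~\cite{Biswas} and Siegel disc boundaries of positive area. A map that is univalent on all of $\C$ is affine, so these examples do not settle the question for entire functions.

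We answer the question in the negative. Before giving the statements, we describe the method.

In~\cite{Ucakar}, as in~\cite{BocThaler,MRW}, the desired function is the limit of entire functions $f_n$, where $f_{n+1}$ is close to $f_n$ on a set $\Pi_n$ and these sets exhaust the plane. One follows a shrinking sequence of neighbourhoods of the future Fatou component, on which the iterates are kept univalent. The iterates carry these neighbourhoods out of $\Pi_n$, and there $f_{n+1}$ can be prescribed freely. A bounded invariant component never leaves $\Pi_n$ once $n$ is large, so this freedom seems to be lost.

We recover it by making the component unbounded at every finite stage, so that it becomes bounded only in the limit. For this we run the whole induction with zero-free Runge approximation, a tool also used in~\cite[Section 4]{Ucakar}. There it is applied to the functions, so that the limit can be lifted by the exponential map. We apply it to their derivatives. Then $f_n$ has no critical points, and if its rotation number is of bounded type, a theorem of Graczyk and \'Swi\k{a}tek~\cite{GS} forces its Siegel disc to be unbounded. Thus the disc contains an invariant annulus all of whose orbits leave $\Pi_n$ within a bounded time. A quasiconformal surgery in this annulus replaces the rotation inside it by any nearby holomorphic map, and hardly changes $f_n$ on $\Pi_n$. This is enough to carry out the method of Anosov and Katok~\cite{AK}, as used by Handel, Herman and Ch\'eritat, within the class of entire functions.

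A continuum is \emph{hereditarily indecomposable} if none of its subcontinua is the union of two proper subcontinua. It is \emph{circle-like} if it admits continuous maps onto the circle with arbitrarily small fibres. A \emph{pseudo-circle} is a hereditarily indecomposable, circle-like continuum that separates the plane. It was constructed by Bing~\cite{Bing} and is unique up to homeomorphism~\cite{Fearnley}. It contains no arcs and is not locally connected.

\begin{theorem}\label{shape}
Let $U\subseteq\C$ be a simply connected domain and let $K\subseteq U$ be compact. Then there exists a transcendental entire function without critical points that has a Siegel disc $\Delta$ such that $K\subseteq\Delta\Subset U$ and $\partial\Delta$ is a pseudo-circle of positive area.
\end{theorem}

\begin{corollary}
There exists an entire function with a bounded invariant Fatou component whose boundary is not a Jordan curve.
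\end{corollary}

In particular, the analogue of the Douady--Sullivan conjecture for bounded Siegel discs of entire functions is false. We are not aware of an earlier example of a bounded Siegel disc of an entire function whose boundary is not a Jordan curve, or has positive area. The next result shows that such discs are common.

\begin{theorem}\label{density}
Let $f_0$ be an entire function without critical points that has an indifferent fixed point at $0$. Then $f_0$ is a locally uniform limit of transcendental entire functions without critical points, each of which has a bounded Siegel disc around the fixed point $0$ whose boundary is a pseudo-circle of positive area.
\end{theorem}

Since the construction passes through unbounded Siegel discs, it says nothing about polynomials. It also gives no control over the growth or the asymptotic values of the limit.

\begin{question}
Is there an entire function of finite order, or one with a bounded set of singular values, that has a bounded Siegel disc which is not a Jordan domain?
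\end{question}

\subsection*{Structure of the paper}
Section~\ref{sec2} collects the results on Siegel discs that we use and the approximation lemma. Section~\ref{sec3} contains the surgery, and shows how to prescribe the shape of an invariant annulus. The shapes that we need are constructed in Section~\ref{sec4}. Theorems~\ref{shape} and~\ref{density} are proved in Section~\ref{sec5}.

\subsection*{Notation}
We write $D_r=\{\abs z<r\}$, $\D=D_1$ and $\A(r,s)=\{r\le\abs z\le s\}$. We put $\norm f_X=\sup_X\abs f$, and $X\Subset Y$ means that $\overline X$ is a compact subset of $\inte Y$. Area is planar Lebesgue measure. The \emph{Riemann map} of a Jordan domain $V\ni0$ is the conformal map $H\colon\D\to V$ with $H(0)=0$ and $H'(0)>0$, extended to a homeomorphism between the closures.

\section{Approximation without critical points}\label{sec2}

A real number $\theta$ is of \emph{bounded type} if there is $c>0$ such that $\abs{\theta-p/q}\ge c/q^2$ for all fractions $p/q$. These numbers are dense in $\R$. By Siegel's theorem, a holomorphic germ fixing $0$ with such a rotation number is conjugate to $R_\theta$ near $0$. We also need the following stability statement.

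\begin{theorem}\label{siegel}
Let $\theta$ be of bounded type and $0<\rho'<\rho$. Let $F_j$ be holomorphic on $D_\rho$, with $F_j(0)=0$, $F_j'(0)=e^{2\pi i\theta}$ and $\norm{F_j-R_\theta}_{D_\rho}\to0$. Then for large $j$ there are univalent maps $h_j\colon D_{\rho'}\to D_\rho$ with $h_j(0)=0$ and $F_j\circ h_j=h_j\circ R_\theta$, and $h_j\to\id$ uniformly.
\end{theorem}

This is what the classical proof of Siegel's theorem by Newton's method gives, see~\cite[Section 2.8]{KH}. We recall why the loss of radius can be made arbitrarily small. Put $\lambda=e^{2\pi i\theta}$, and let $F=R_\theta+u$ with $u=\sum_{k\ge2}u_kz^k$ and $\norm u_{D_r}=\varepsilon$. The function $w=\sum_{k\ge2} u_kz^k/(\lambda^k-\lambda)$ satisfies $\norm w_{D_{r-\sigma}}\le C\varepsilon\sigma^{-2}$. If $\varepsilon\sigma^{-3}$ is small, conjugating $F$ by $\id+w$ leaves an error of at most $C\varepsilon^2\sigma^{-3}$ on $D_{r-5\sigma}$. One starts with $\sigma=(\rho-\rho')/20$ and halves $\sigma$ at each step. If the initial error is small, the conjugacies converge to a map close to the identity.

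The second result we use is due to Graczyk and \'Swi\k{a}tek~\cite{GS}.

\begin{theorem}\label{gs}
If a Siegel disc of a holomorphic map has a rotation number of bounded type and is compactly contained in the domain of the map, then its boundary contains a critical point.
\end{theorem}

Our induction runs through the following objects.

\begin{definition}
A pair $(f,\psi)$ is \emph{admissible} if $f$ is a non-affine entire function without critical points, $\psi$ is univalent on a neighbourhood of $\overline\D$ with $\psi(0)=0$, and $f\circ\psi=\psi\circ R_\theta$ for some $\theta$ of bounded type.
\end{definition}

\begin{lemma}\label{unbounded}
If $(f,\psi)$ is admissible, then $\psi$ extends to a conformal map from a disc $D_{\rho_*}$, with $\rho_*>1$, onto the Siegel disc of $f$ around $0$. This Siegel disc is unbounded.
\end{lemma}

\begin{proof}
The image under $\psi$ of a disc slightly larger than $\D$ is bounded and invariant, so it lies in a Siegel disc. Since $\theta$ is irrational, two local linearizations differ by a linear map. This gives the extension. The last claim follows from Theorem~\ref{gs}, because $f$ has no critical points.
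\end{proof}

Admissible pairs are obtained by zero-free approximation, as in~\cite[Lemma 5]{Ucakar}, applied to the derivative.

\begin{lemma}\label{runge}
Let $g$ be holomorphic and without critical points on a simply connected domain $Y$. Let $\Psi$ be univalent on a neighbourhood of $\overline\D$, with values in $Y$, such that $\Psi(0)=0$ and $g\circ\Psi=\Psi\circ R_\theta$ for some $\theta$ of bounded type. Then there are admissible pairs $(f_j,\psi_j)$ such that $f_j\to g$ locally uniformly on $Y$ and $\psi_j\to\Psi$ uniformly on a neighbourhood of $\overline\D$.
\end{lemma}

\begin{proof}
Write $g'=e^P$ with $P$ holomorphic on $Y$. By Runge's theorem there are non-constant polynomials $P_j$, with $P_j(0)=P(0)$, that converge to $P$ locally uniformly on $Y$. The functions $f_j(z)=\int_0^ze^{P_j(w)}\,dw$ are entire, are not affine and have no critical points. They converge to $g$, and $f_j'(0)=e^{2\pi i\theta}$.

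Choose $1<\rho'<\rho$ such that $\Psi$ is defined and univalent near $\overline{D_\rho}$. For large $j$ the maps $F_j=\Psi^{-1}\circ f_j\circ\Psi$ are defined on $D_\rho$, and they converge uniformly to $R_\theta$. We take $h_j$ from Theorem~\ref{siegel} and set $\psi_j=\Psi\circ h_j$.
\end{proof}

\section{Prescribing the shape of an invariant annulus}\label{sec3}

The first lemma is the heart of the paper. It says that every small perturbation of the rotation can be inserted into $f$ with little effect on a given large disc. As usual in quasiconformal surgery~\cite{Shishikura}, the point is to bound the number of times that an orbit meets the set where the map is not holomorphic. Here the bound comes from Lemma~\ref{unbounded}.

\begin{lemma}\label{surgery}
Let $(f,\psi)$ be admissible with rotation number $\theta$, let $\psi(\overline\D)\subseteq D_R$, and let $\varepsilon>0$. Then there are $\rho>1$ and $\eta>0$ with the following property. For every holomorphic function $F$ on $D_\rho$ with $\norm{F-R_\theta}_{D_\rho}<\eta$, there are a quasiconformal homeomorphism $\chi$ of $\C$ fixing $0$, and a holomorphic function $g$ without critical points on $Y=\chi(D_{R+1})$, such that:
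\begin{enumerate}
\item $D_R\Subset Y$, $\norm{g-f}_{D_R}<\varepsilon$ and $\norm{\chi-\id}_{D_R}<\varepsilon$,
\item $\Area(\chi(E))>\Area(E)-\varepsilon$ for every compact set $E\subseteq D_R$,
\item if $W\subseteq\D$ is open and $F(W)\subseteq W$, then $\chi\circ\psi$ is conformal on $W$, and $g\circ\chi\circ\psi=\chi\circ\psi\circ F$ on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{unbounded}, $\psi$ maps $D_{\rho_*}$ conformally onto an unbounded Siegel disc $\Delta$. Hence there is an open disc $B\subseteq D_{\rho_*}$ with $\psi(B)\cap D_{R+1}=\emptyset$. Let $\zeta_0$ be its centre and $4\sigma$ its radius. Since $B$ is disjoint from $\overline\D$, we have $\abs{\zeta_0}\ge1+4\sigma$. We set
\[T=\A(\abs{\zeta_0}-\sigma,\abs{\zeta_0}+\sigma)\quad\text{and}\quad\rho=\abs{\zeta_0}+2\sigma.\]
As $\theta$ is irrational, there is an integer $N$ such that every $\zeta\in T$ satisfies $\abs{R_\theta^j(\zeta)-\zeta_0}<2\sigma$ for some $0\le j<N$. We also fix a smooth function $\beta\colon\C\to[0,1]$ that equals $1$ for $\abs\zeta\le\abs{\zeta_0}-\sigma$ and $0$ for $\abs\zeta\ge\abs{\zeta_0}+\sigma$. These choices do not depend on $F$, and neither do the constants implicit below.

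Let $0<\eta<\sigma/N$, let $F$ be as in the statement, and put
\[\widehat F=R_\theta+\beta\cdot(F-R_\theta),\]
where the second term is zero outside $D_\rho$. By the Cauchy estimates, the $C^1$ distance from $\widehat F$ to $R_\theta$ is $O(\eta)$. So for small $\eta$ the map $\widehat F$ is a diffeomorphism of $\C$ with dilatation $1+O(\eta)$. It is holomorphic outside $T$ and preserves $D_{\rho_*}$. Moreover $|\widehat F^j-R_\theta^j|\le j\eta$, so the $\widehat F$-orbit of each point of $T$ enters $B$ in fewer than $N$ steps.

Define $G=\psi\circ\widehat F\circ\psi^{-1}$ on $\Delta$ and $G=f$ elsewhere. Then $G$ agrees with $f$ outside a compact subset of $\Delta$. It is a local diffeomorphism of $\C$ with dilatation $1+O(\eta)$, it is holomorphic outside $\psi(T)$, and $\norm{G-f}_\C=O(\eta)$.

For $z\in\C$, let $n(z)$ be the least $n\ge0$ with $G^n(z)\notin D_{R+1}$, and let $n(z)=\infty$ if there is none. We have just seen that
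\begin{equation}\label{exit}
n(z)<N\quad\text{for all }z\in\psi(T).
\end{equation}
If $n=n(z)$ is finite, let $\mu(z)$ be the Beltrami coefficient of $G^n$ at $z$. Otherwise let $\mu(z)=0$. Then $\mu$ is measurable and vanishes outside $D_{R+1}$. By~\eqref{exit}, at most $N$ of the points $z,G(z),\dots,G^{n-1}(z)$ lie in $\psi(T)$, so $\norm\mu_\infty=O(\eta)$.

We claim that $G^*\mu=\mu$ on $D_{R+1}$. Let $z\in D_{R+1}$. If $n(z)$ is finite, then $n(G(z))=n(z)-1$, and the claim is the chain rule. If $n(z)=\infty$, then $\mu(z)=\mu(G(z))=0$, and $G$ is holomorphic near $z$ by~\eqref{exit}.

Let $\chi$ be the normal solution of the Beltrami equation $\chi_{\bar z}=\mu\chi_z$, see~\cite[Chapter V]{Ahlfors}. It fixes $0$ and satisfies $\chi_z=1+S\chi_{\bar z}$, where the Beurling transform $S$ is an isometry of $L^2(\C)$. By the claim, $g=\chi\circ G\circ\chi^{-1}$ is holomorphic on $Y=\chi(D_{R+1})$. It is locally injective, so it has no critical points.

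As $\eta\to0$ we have $\chi\to\id$ locally uniformly, uniformly in the choice of $F$. This gives (1) for small $\eta$. Furthermore,
\[\norm{\chi_z-1}_{L^2}=\norm{\chi_{\bar z}}_{L^2}\le\frac{\norm\mu_{L^2}}{1-\norm\mu_\infty}=O(\eta).\]
So the Jacobian of $\chi$ tends to $1$ in $L^1(D_R)$, which gives (2).

Finally, let $W$ be as in (3). Since $\widehat F=F$ on $\D$, the set $\psi(W)\subseteq D_R$ is forward invariant under $G$. Hence $n=\infty$ and $\mu=0$ on $\psi(W)$, so $\chi$ is conformal there. The conjugacy holds by the definition of $g$.
\end{proof}

The perturbations that we insert are of Anosov--Katok type. They consist of a rational rotation composed with a short flow that commutes with it; compare~\cite{Cheritat}.

\begin{lemma}\label{flow}
Let $V\ni0$ be a Jordan domain that is invariant under $R_{1/q}$, and let $H$ be its Riemann map. Let $p\in\Z$, $s\in(0,1)$ and $\rho,\eta,\tau>0$. Then there are a univalent map $\widetilde H\colon D_s\to V$ fixing $0$, a number $\theta'$ of bounded type, and a holomorphic function $F$ on a disc containing $D_\rho\cup V$, such that
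\[\|\widetilde H-H\|_{D_s}<\tau,\qquad\norm{F-R_{p/q}}_{D_\rho}<\eta,\qquad F\circ\widetilde H=\widetilde H\circ R_{\theta'}.\]
\end{lemma}

\begin{proof}
The map $h=H^{-1}$ commutes with $R_{1/q}$. Hence $u(z)=h(z)/(zh'(z))$ is a zero-free holomorphic function on $V$ with $u(0)=1$ and $u\circ R_{1/q}=u$. By Runge's theorem, $u$ is a locally uniform limit of polynomials $u_j$. After averaging over the powers of $R_{1/q}$ and normalizing, we may assume that $u_j\circ R_{1/q}=u_j$ and $u_j(0)=1$.

Fix $s<s'<1$. For large $j$, the polynomial $u_j$ has no zeros in $H(D_{s'})$, and on this domain we define
\[h_j(z)=h'(0)\,z\exp\int_0^z\Bigl(\frac1{u_j(w)}-1\Bigr)\frac{dw}w.\]
The same formula with $u$ in place of $u_j$ gives $h$, so $h_j\to h$. Also, $h_j$ commutes with $R_{1/q}$ and satisfies $zu_jh_j'=h_j$. Fix $j$ so large that $h_j$ has an inverse branch $\widetilde H$ on $D_s$ that fixes $0$ and satisfies $\|\widetilde H-H\|_{D_s}<\tau$. This branch also commutes with $R_{1/q}$.

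Let $\Phi_t$ be the time-$t$ map of the polynomial differential equation $\dot z=2\pi i\,zu_j(z)$. On any given disc, $\Phi_t$ is defined and holomorphic for small real $t$, and tends uniformly to the identity as $t\to0$. The identity $zu_jh_j'=h_j$ shows that $\Phi_t\circ\widetilde H=\widetilde H\circ R_t$. We choose a small $t$ for which $\theta'=p/q+t$ is of bounded type, and take $F=R_{p/q}\circ\Phi_t$.
\end{proof}

Combining these lemmas, we can make an invariant annulus follow any sufficiently symmetric Jordan curve. It is essential that $q_0$ below does not depend on the curve.

\begin{proposition}\label{step}
Let $(f,\psi)$ be admissible and let $R,\varepsilon>0$. Then there is $q_0$ with the following property. Let $q\ge q_0$, let $\gamma\subseteq\D$ be a Jordan curve that surrounds $0$ and is invariant under $R_{1/q}$, and let $H_0$ be the Riemann map of its interior. Then there are an admissible pair $(\tilde f,\tilde\psi)$ and $r\in(0,1)$ such that:
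\begin{enumerate}
\item $\|\tilde f-f\|_{D_R}<\varepsilon$,
\item $\bigl|\tilde\psi(w)-\psi(H_0(w/\abs w))\bigr|<\varepsilon$ for all $w\in\A(r,1)$,
\item $\Area\bigl(\tilde\psi(\A(r,1))\bigr)>\Area(\psi(\gamma))-\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may enlarge $R$ so that $\psi(\overline\D)\subseteq D_R$. Let $\theta$ be the rotation number of $f$, and take $\rho$ and $\eta$ from Lemma~\ref{surgery}, applied with $\varepsilon/4$. Choose $q_0$ such that for each $q\ge q_0$ there is $p\in\Z$ with $\norm{R_{p/q}-R_\theta}_{D_\rho}<\eta/2$.

Now let $q$ and $\gamma$ be given. Choose $s_0\in(0,1)$ such that
\begin{equation}\label{radial}
\abs{\psi(H_0(w))-\psi(H_0(w/\abs w))}<\varepsilon/4\quad\text{for }w\in\A(s_0,1).
\end{equation}
The level curves of the conformal map from the exterior of $\D$ onto the exterior of $\gamma$ are invariant under $R_{1/q}$, and they converge uniformly to $\gamma$ as parametrized curves. By Rad\'o's theorem~\cite[Theorem 2.11]{Pommerenke}, this implies that the Riemann maps of their interiors converge to $H_0$ uniformly on $\overline\D$. Hence one of these interiors $V$, with Riemann map $H$, satisfies
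\[\gamma\subseteq V\subseteq\D,\qquad H(\overline{D_{s_0}})\cap\gamma=\emptyset,\qquad\norm{\psi\circ H-\psi\circ H_0}_\D<\varepsilon/4.\]
Choose $s_0<s_1<s<1$ with $\gamma\subseteq H(D_{s_1})$.

We apply Lemma~\ref{flow} with $\eta/2$ in place of $\eta$, and obtain $\widetilde H$, $\theta'$ and $F$. If $\tau$ is small enough, then
\begin{equation}\label{close}
\gamma\subseteq\widetilde H(\inte\A(s_0,s_1))\quad\text{and}\quad\|\psi\circ\widetilde H-\psi\circ H_0\|_{D_s}<\varepsilon/4.
\end{equation}
Since $\norm{F-R_\theta}_{D_\rho}<\eta$, Lemma~\ref{surgery} provides $\chi$ and $g$. The domain $W=\widetilde H(D_s)\subseteq\D$ is invariant under $F$. Therefore
\[\Psi(w)=\chi\circ\psi\circ\widetilde H(s_1w)\]
is univalent near $\overline\D$, fixes $0$ and satisfies $g\circ\Psi=\Psi\circ R_{\theta'}$. Put $r=s_0/s_1$. By~\eqref{close}, the compact set $\chi(\psi(\gamma))$ lies in $\Psi(\inte\A(r,1))$.

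By Lemma~\ref{runge}, there is an admissible pair $(\tilde f,\tilde\psi)$ with
\[\|\tilde f-g\|_{D_R}<\varepsilon/4,\qquad\|\tilde\psi-\Psi\|_{\overline\D}<\varepsilon/4,\qquad\chi(\psi(\gamma))\subseteq\tilde\psi(\A(r,1)).\]
Items (1) and (3) now follow from items (1) and (2) of Lemma~\ref{surgery}. For (2), we add the four errors coming from $\tilde\psi-\Psi$, from $\chi-\id$, from~\eqref{close} and from~\eqref{radial}.
\end{proof}

\section{Crooked curves of large area}\label{sec4}

This section is purely topological. It supplies the curves to which Proposition~\ref{step} will be applied.

\begin{definition}
A continuous real function $x$ on an interval is \emph{$\delta$-crooked between $s$ and $t$} if there are $s'$ and $t'$ such that the sequence $s,s',t',t$ is weakly monotone and
\[\abs{x(s')-x(t)}\le\delta,\qquad\abs{x(t')-x(s)}\le\delta.\]
\end{definition}

This property is symmetric in $s$ and $t$, and is preserved by monotone changes of parameter. The next lemma is the classical construction behind the pseudo-arc, see~\cite{Bing}. We include the short proof.

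\begin{lemma}\label{interval}
For each integer $m\ge1$ there is a continuous map $b_m\colon[0,1]\to[0,m]$, with $b_m(0)=0$ and $b_m(1)=m$, that is $1$-crooked between any two points.
\end{lemma}

\begin{proof}
For $m\le2$ a linear map works, with $s'=t'=(s+t)/2$. For $m\ge3$, let $b_m$ run through $b_{m-1}$, then $m-1-b_{m-2}$, and then $1+b_{m-1}$ on the consecutive thirds $J_1,J_2,J_3$ of $[0,1]$. By induction, $b_m$ is $1$-crooked between any two points of the same third.

Let $s<t$ lie in different thirds, and put $u=b_m(s)$ and $w=b_m(t)$. We are done if $b_m$ takes the value $u$ and afterwards the value $w$ on one of the intervals $J_i\cap[s,t]$. If $u\ge w$, then $1\le w\le u\le m-1$, and this happens for $i=2$. Suppose that $u<w$. It happens for $i=1$ if $s\in J_1$ and $w\le m-1$, and for $i=3$ if $t\in J_3$ and $u\ge1$. In the only remaining case $s\in J_1$, $t\in J_3$, $u<1$ and $w>m-1$. Then we can take $s'=1/3$ and $t'=2/3$.
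\end{proof}

\begin{lemma}\label{curves}
Let $0<r'<r''$, let $\delta,\varepsilon>0$, and let $q\ge1/\delta$ be an integer. Then there are a continuous function $x\colon\R\to\R$ with $x(t+1)=x(t)+1$, and a Jordan curve $\gamma\colon\R/\Z\to\A(r',r'')$, such that:
\begin{enumerate}
\item $x$ is $3\delta$-crooked between $s$ and $t$ whenever $\abs{x(s)-x(t)}\le3$,
\item a continuous branch of $\frac1{2\pi}\arg\gamma(t)$ differs from $x(t)$ by at most $2\delta$,
\item the image of $\gamma$ is invariant under $R_{1/q}$, and $\Area(\A(r',r'')\setminus\gamma)<\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $m\ge3/\delta$ and set
\[a(t)=\frac3m\,b_m\bigl(2\dist(qt,\Z)\bigr),\qquad x(t)=t+a(t).\]
The function $a$ has period $1/q$ and maps every closed interval of length $1/q$ onto $[0,3]$. By Lemma~\ref{interval} and the intermediate value theorem, it is $\delta$-crooked between any two points.

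To prove (1), let $s<t$. If $t-s\le2/q$, then the points $s',t'$ that work for $a$ also work for $x$, with an error of at most $\delta+2/q\le3\delta$. Otherwise put $u=\max\{s,x(t)-3\}$. Then $u\in[s,t]$, and both $x(t)-u$ and $x(s)-u$ lie in $[0,3]$. Here we used $x(t)-x(s)\le3$. Take an interval of length $2/q$ in $[s,t]$ that contains $u$. Choose $s'$ in its first half with $a(s')=x(t)-u$, and $t'$ in its second half with $a(t')=x(s)-u$. Then
\[\abs{x(s')-x(t)}=\abs{s'-u}\le2\delta,\qquad\abs{x(t')-x(s)}=\abs{t'-u}\le2\delta.\]

Next, divide the strip $\R\times[0,3]$ into the rectangles
\[[k/q,(k+1)/q]\times[3j/m,3(j+1)/m],\qquad k\in\Z,\quad0\le j<m.\]
The graph of $a$ has a subarc in the interior of each rectangle. That interior also contains arcs whose area is as close as we like to the area of the rectangle~\cite{Osgood}. By the Schoenflies theorem, any two arcs in the interior of a rectangle are related by a homeomorphism of the rectangle that fixes its boundary pointwise. Hence there is a homeomorphism $\Theta$ of the strip that preserves every rectangle, commutes with translation by $(1/q,0)$, and maps the graph of $a$ onto a set that fills each rectangle up to an arbitrarily small proportion of its area.

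The map
\[E(t,v)=\Bigl(r'+\frac v3(r''-r')\Bigr)e^{2\pi i(t+v)}\]
is a diffeomorphism from $(\R/\Z)\times[0,3]$ onto $\A(r',r'')$. It conjugates translation by $(1/q,0)$ to $R_{1/q}$. Thus $\gamma(t)=E(\Theta(t,a(t)))$ is a Jordan curve that satisfies (3), for a suitable $\Theta$. Since $\Theta$ changes each coordinate by at most $\delta$, it also satisfies (2).
\end{proof}

\section{Siegel discs bounded by pseudo-circles}\label{sec5}

Both theorems are consequences of the following proposition.

\begin{proposition}\label{main}
Let $(f_1,\psi_1)$ be admissible, let $r_1\in(0,1)$, and let $R,\varepsilon>0$. Then there exists a transcendental entire function $f$ without critical points, with $f(0)=0$ and $\norm{f-f_1}_{D_R}\le\varepsilon$, that has a Siegel disc $\Delta$ such that $\psi_1(D_{r_1})\subseteq\Delta\Subset\psi_1(\D)$ and $\partial\Delta$ is a pseudo-circle of positive area.
\end{proposition}

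\begin{proof}
Since $f_1$ is not affine, we may decrease $\varepsilon$ so that $\norm{f_1-L}_{D_R}>\varepsilon$ for every polynomial $L$ of degree at most one.

We construct admissible pairs $(f_n,\psi_n)$, radii $r_n\in(0,1)$ and numbers $\delta_n\in(0,1/20]$. We write
\[I_n=\psi_n(D_{r_n}),\qquad A_n=\psi_n(\A(r_n,1)),\qquad O_n=\psi_n(\overline\D)=I_n\cup A_n.\]
The \emph{angle} $\alpha_n\colon A_n\to\R/\Z$ is defined by $\alpha_n(\psi_n(re^{2\pi it}))=t$. The annulus $A_n$ surrounds $0$, so $\widetilde A_n=\exp^{-1}(A_n)$ is its universal cover. We fix a continuous lift $\tilde\alpha_n\colon\widetilde A_n\to\R$ of the angle. With $a_n=2^{-n}\Area(A_1)/6$, the following will hold for all $n\ge1$:
\begin{enumerate}
\item $\norm{f_{n+1}-f_n}_{D_{R+n}}<2^{-n}\varepsilon$,
\item $I_n\Subset I_{n+1}$ and $O_{n+1}\Subset O_n$, so that $A_{n+1}\subseteq A_n$,
\item $\Area(A_{n+1})>\Area(A_n)-3a_n$,
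\item two points of $A_{n+1}$ whose angles $\alpha_{n+1}$ differ by at most $9\delta_{n+1}$ are at distance less than $2^{-n}$,
\item there is a continuous function $X_n\colon\R\to\R$ that is $3\delta_n$-crooked between $s$ and $t$ whenever $\abs{X_n(s)-X_n(t)}\le3$, and that satisfies
\[\abs{\tilde\alpha_n-X_n\circ\tilde\alpha_{n+1}}\le3\delta_n\quad\text{on }\widetilde A_{n+1}.\]
\end{enumerate}

\subsection*{The base case}
The pair $(f_1,\psi_1)$ and the radius $r_1$ are given, and we put $\delta_1=1/20$.

\subsection*{The inductive step}
Suppose that $(f_n,\psi_n)$, $r_n$ and $\delta_n$ have been chosen. Take $r_n<r'<r''<1$ such that $A'=\psi_n(\A(r',r''))$ has area greater than $\Area(A_n)-a_n$. Then choose
\[0<\varepsilon_n<\min\{2^{-n}\varepsilon,\ 2^{-n-1},\ a_n\}\]
so small that, for each $z\in A'$, the disc of radius $\varepsilon_n$ about $z$ lies in $\inte A_n$, and $\alpha_n$ stays within $\delta_n$ of $\alpha_n(z)$ on this disc.

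Proposition~\ref{step}, applied to $(f_n,\psi_n)$, $R+n$ and $\varepsilon_n$, gives a number $q_0$. We fix an integer $q\ge\max\{q_0,1/\delta_n\}$. Lemma~\ref{curves}, with $\delta=\delta_n$, gives a function $x$ and a curve $\gamma$ in $\A(r',r'')$, which we choose so that $\Area(\psi_n(\gamma))>\Area(A')-a_n$. This curve winds once positively around $0$. So the Riemann map $H_0$ of its interior satisfies $H_0(e^{2\pi it})=\gamma(\kappa(t))$ for an increasing homeomorphism $\kappa$ of $\R$ with $\kappa(t+1)=\kappa(t)+1$.

Let $(f_{n+1},\psi_{n+1})$ and $r_{n+1}$ be given by Proposition~\ref{step} for this curve. Items (1) and (3) hold at once. We also have
\begin{equation}\label{follow}
\abs{\psi_{n+1}(re^{2\pi it})-\psi_n(\gamma(\kappa(t)))}<\varepsilon_n\quad\text{for }r_{n+1}\le r\le1,\ t\in\R.
\end{equation}
By the choice of $\varepsilon_n$, both boundary curves of $A_{n+1}$ lie in $\inte A_n$ and are homotopic there to $\psi_n\circ\gamma$. This proves (2). By~\eqref{follow}, any two points in the same fibre of $\alpha_{n+1}$ are at distance less than $2\varepsilon_n<2^{-n}$. By compactness, (4) holds for a sufficiently small $\delta_{n+1}$.

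Finally, by~\eqref{follow} and item (2) of Lemma~\ref{curves}, the continuous function $\tilde\alpha_n-x\circ\kappa\circ\tilde\alpha_{n+1}$ stays within $3\delta_n<1/2$ of $\Z$. Since $\widetilde A_{n+1}$ is connected, it stays within $3\delta_n$ of a single integer $k$. Then $X_n=x\circ\kappa+k$ satisfies (5).

\subsection*{Verification of the topology}
We set
\[\Omega=\bigcup_{n\ge1}I_n,\qquad\Gamma=\bigcap_{n\ge1}A_n,\qquad O=\bigcap_{n\ge1}O_n.\]
By (2), $\Omega$ is a domain, $\Gamma$ is a continuum, and the compact set $O$ is their disjoint union. By (3), $\Area(\Gamma)\ge\Area(A_1)/2>0$.

Each fibre of $\alpha_n$ is an arc that joins a point of $\partial I_n\subseteq\Omega$ to a point of $\partial O_n\subseteq\C\setminus O$. By (4), the diameters of these arcs tend to zero. Hence every point of $\Gamma$ is a limit both of points of $\Omega$ and of points outside $O$, so
\begin{equation}\label{boundary}
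\partial\Omega=\Gamma\quad\text{and}\quad\inte O=\Omega.
\end{equation}
In particular, $\Gamma$ separates the plane, and every fibre of $\alpha_n$ meets $\Gamma$. The maps $\alpha_n|_\Gamma$ therefore show that $\Gamma$ is circle-like.

To see that $\Gamma$ is hereditarily indecomposable, it suffices to show that if two subcontinua $P$ and $Q$ intersect, then one contains the other. Suppose instead that there are points $z_P\in P\setminus Q$ and $z_Q\in Q\setminus P$. Choose $n\ge2$ such that $2^{1-n}$ is smaller than both $\dist(z_P,Q)$ and $\dist(z_Q,P)$. By (4),
\begin{equation}\label{apart}
\dist(\alpha_n(z_Q),\alpha_n(P))>9\delta_n\quad\text{and}\quad\dist(\alpha_n(z_P),\alpha_n(Q))>9\delta_n.
\end{equation}
Thus neither $\alpha_n(P)$ nor $\alpha_n(Q)$ is the whole circle. So $P$ and $Q$ lift homeomorphically to continua $\widetilde P,\widetilde Q\subseteq\widetilde A_{n+1}$, on each of which $\tilde\alpha_n$ varies by less than $1$. We choose the lifts so that they intersect.

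Let $\tilde z_P\in\widetilde P$ and $\tilde z_Q\in\widetilde Q$ be the lifts of $z_P$ and $z_Q$, and put $s=\tilde\alpha_{n+1}(\tilde z_P)$ and $t=\tilde\alpha_{n+1}(\tilde z_Q)$. By (5), we have $\abs{X_n(s)-X_n(t)}\le2+6\delta_n\le3$. Hence there are $s'$ and $t'$, with $s,s',t',t$ weakly monotone, such that
\[\abs{X_n(s')-X_n(t)}\le3\delta_n,\qquad\abs{X_n(t')-X_n(s)}\le3\delta_n.\]
The intervals $J_P=\tilde\alpha_{n+1}(\widetilde P)\ni s$ and $J_Q=\tilde\alpha_{n+1}(\widetilde Q)\ni t$ intersect, so their union contains $s'$. If $s'\in J_P$, then by (5) some $z\in\widetilde P$ satisfies $\abs{\tilde\alpha_n(z)-\tilde\alpha_n(\tilde z_Q)}\le9\delta_n$. If $s'\in J_Q$, then also $t'\in J_Q$, and some $z\in\widetilde Q$ satisfies $\abs{\tilde\alpha_n(z)-\tilde\alpha_n(\tilde z_P)}\le9\delta_n$. Both cases contradict~\eqref{apart}. We conclude that $\Gamma$ is a pseudo-circle.

\subsection*{Verification of the dynamics}
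By (1), the functions $f_n$ converge locally uniformly to an entire function $f$ with $\norm{f-f_1}_{D_R}\le\varepsilon$. This function is not affine, and it satisfies $f(0)=0$ and $\abs{f'(0)}=1$. By Hurwitz's theorem it has no critical points, so it is transcendental.

If $z\in\Omega$, then $f_n(z)\in f_n(I_n)=I_n\subseteq O$ for all large $n$, and hence $f(z)\in O$. Since $f$ is an open map,~\eqref{boundary} gives $f(\Omega)\subseteq\Omega$. As $\Omega$ is bounded, it lies in the Fatou set. It contains the indifferent fixed point $0$, so it lies in a Siegel disc $\Delta$ around $0$.

An open set that is forward invariant under an irrational rotation is invariant under all rotations. In the linearizing coordinate of $\Delta$, the domain $\Omega$ is therefore a round disc centred at $0$. If it were a proper subdisc, then $\Gamma=\partial\Omega$ would be an analytic Jordan curve, which it is not. Hence $\Delta=\Omega$ and $\partial\Delta=\Gamma$. By (2), we have $I_1\subseteq\Delta\Subset\psi_1(\D)$.
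\end{proof}

\begin{proof}[Proof of Theorem~\ref{shape}]
After a translation, and after replacing $U$ by a large disc if $U=\C$, we may assume that there is a conformal map $\varphi\colon\D\to U$ with $\varphi(0)=0$. Choose $0<s_0<s_1<1$ with $K\subseteq\varphi(D_{s_0})$, and put $r_1=s_0/s_1$. Fix $\theta$ of bounded type. We apply Lemma~\ref{runge} on $Y=U$ to
\[g=\varphi\circ R_\theta\circ\varphi^{-1}\quad\text{and}\quad\Psi(w)=\varphi(s_1w).\]
This gives an admissible pair $(f_1,\psi_1)$ with $K\subseteq\psi_1(D_{r_1})$ and $\psi_1(\D)\subseteq U$. The theorem now follows from Proposition~\ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{density}]
Let $R,\varepsilon>0$. Choose a small $t\in\R$ such that $g=e^{2\pi it}f_0$ has a rotation number of bounded type at $0$ and $\norm{g-f_0}_{D_R}<\varepsilon$. By Siegel's theorem, $g$ has a local linearizing map $\Psi$, which we rescale so that it is univalent near $\overline\D$. Lemma~\ref{runge}, with $Y=\C$, gives an admissible pair $(f_1,\psi_1)$ with $\norm{f_1-g}_{D_R}<\varepsilon$. Proposition~\ref{main} then gives a function $f$ of the required kind with $\norm{f-f_0}_{D_R}<3\varepsilon$.
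\end{proof}

\begin{remark}
The rotation numbers of the functions $f_n$ are all of bounded type, but by Theorem~\ref{gs} that of the limit is not. This is how the Siegel disc can be unbounded at every stage of the construction and still be bounded in the limit.
\end{remark}

\end{document}
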